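\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\K}{\mathtt{K}}
\newcommand{\End}{\mathtt{End}}
\newcommand{\Mat}{\mathtt{Mat}}
\newcommand{\Pic}{\mathtt{Pic}}
\newcommand{\Spec}{\mathtt{Spec}}
\newcommand{\Ch}{\mathtt{Ch}}
\newcommand{\gr}{\mathtt{gr}}
\newcommand{\tr}{\mathtt{Tr}}
\newcommand{\len}{\mathtt{len}}

\begin{document}
\title{Morita Classes of Cherednik Algebras and a Conjecture of Stafford}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Stafford's two-generator conjecture for all simple symplectic reflection algebras, for all simple quotients of enveloping algebras of complex semisimple Lie algebras, and for all simple quantizations of conical symplectic singularities with conical slices. Over these algebras every finitely generated torsion module is cyclic. As an application, we classify the projective modules of rank at least two over any simple Cherednik algebra, and find all the algebras in its Morita class that are not domains.
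\end{abstract}
\maketitle

\section{Introduction}
This paper is about the algebras that are Morita equivalent to a Cherednik algebra. Berest, Etingof and Ginzburg \cite{BEG} determined, in type $A$ and for transcendental parameters, which Cherednik algebras share a Morita class. We ask what else lies in such a class. This is a question about projective modules. We answer it in every rank except rank one, by proving a conjecture of Stafford for a large family of simple algebras. We begin with some notation.

Let $(V,\omega)$ be a nonzero complex symplectic vector space and $\Gamma\subset\mathtt{Sp}(V)$ a finite group. Let $c$ be a class function on the set of $s\in\Gamma$ with $\mathtt{rk}(1-s)=2$. The \emph{symplectic reflection algebra} $H_c$ of \cite{EG} is the quotient of $T(V)\#\Gamma$ by the relations
$$
uv-vu=\omega(u,v)+\sum_s c_s\,\omega_s(u,v)\,s\ ,\qquad u,v\in V\ ,
$$
where $\omega_s$ equals $\omega$ on the image of $1-s$ and has radical $\mathtt{Ker}(1-s)$. Rational Cherednik algebras correspond to a reflection group $\Gamma$ acting on $V=\mathfrak h\oplus\mathfrak h^*$. Let $\e\in\C\Gamma$ be the averaging idempotent and put $B_c:=\e H_c\e$. This is a Noetherian domain.

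We call $c$ \emph{regular} if $H_c$ is simple. For a Coxeter group this holds whenever the Hecke algebra at $q=e^{2\pi ic}$ is semisimple (\cite{BEG0}, Theorem~3.1). If $c$ is regular, then $B_c$ is simple and Morita equivalent to $H_c$. Quillen's theorem then identifies $\K_0(B_c)$ with the group $\K_0(\C\Gamma)$ of virtual representations, and rank corresponds to dimension. The argument is in \cite{BEG}, Section~2, and works for any $\Gamma$. Throughout, modules are finitely generated right modules unless stated otherwise.

For trivial $\Gamma$ we have a Weyl algebra, and the basic result is the following.
\begin{theorem}[Stafford \cite{S2}]\label{T0}
Over a complex Weyl algebra, every right ideal is generated by two elements, and every projective module of rank at least two is free.
\end{theorem}
The assertion that right ideals have two generators in \emph{every} simple Noetherian ring is known as Stafford's conjecture; see \cite{Bel} for its background. Our first result extends Theorem~\ref{T0} to all $\Gamma$ and all regular $c$.

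\begin{theorem}\label{T1}
Let $c$ be regular.

$(a)$ The map $P\mapsto[P]$ is a bijection from isomorphism classes of projective $B_c$-modules of rank $\geq2$ to virtual representations of $\Gamma$ of dimension $\geq2$. Each virtual representation of dimension $1$ is the class of a projective right ideal.

$(b)$ The algebras that are Morita equivalent to $H_c$ and are not domains are precisely the algebras $E_\alpha:=\End(P_\alpha)$, where $\dim\alpha\geq2$ and $P_\alpha$ is the projective module of class $\alpha$. One has $E_\alpha\cong E_\beta$ if and only if $\alpha$ and $\beta$ are conjugate under the Picard group $\Pic(B_c)$.

$(c)$ In any algebra Morita equivalent to $H_c$, every right ideal is generated by two elements.
\end{theorem}

This follows from a more general theorem. By a \emph{filtered algebra of weight} $\ell\geq1$ we mean an algebra $A=\bigcup F_i$ with $F_0=\C$, with $[F_i,F_j]\subseteq F_{i+j-\ell}$, and with $\gr A$ finitely generated. Then $\gr A$ is a Poisson algebra. We call $A$ \emph{admissible} if it is simple, infinite-dimensional, and of one of the following kinds.
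\begin{enumerate}
\item[(I)] $A$ is a filtered quantization of a conical symplectic singularity whose formal slices to symplectic leaves are again conical (see \cite{L5}, Section~2.4).
\item[(II)] $A$ is a quotient of $U(\g)$, where $\g$ is a complex semisimple Lie algebra.
\end{enumerate}
The condition on slices in (I) holds for $V/\Gamma$, for nilpotent cones and their Slodowy slices, and for quiver varieties that are symplectic singularities. Algebras of kind (I) are domains, while those of kind (II) need not be. A module is called \emph{torsion} if each of its elements is killed by a non-zero-divisor.

\begin{theorem}\label{T2}
Let $A$ be admissible.

$(a)$ For every non-zero-divisor $d\in A$ there is $f\in A$ such that
\begin{equation}\label{main}
dA+fdA=A\ .
\end{equation}
Every torsion $A$-module is cyclic, and every right ideal of $A$ is generated by two elements.

$(b)$ Suppose that $A$ is a domain. Then $A$ has stable rank at most two. Every module $M$ of rank $\geq2$ has a direct summand isomorphic to $A$, and $M\oplus A\cong M'\oplus A$ implies $M\cong M'$.
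\end{theorem}
The opposite of an admissible algebra is admissible, so the same holds on the left.

Here is the plan of the proof. Everything follows from (\ref{main}) by elementary arguments (Sections~4 and~5). To obtain (\ref{main}), we take $f=x^N$ for a very general element $x$ of large degree. We then show that the characteristic variety of $A/(dA+fdA)$ is empty. A local computation shows that this variety avoids every point of the hypersurface defined by $x$ at which the Hamiltonian flow of $x$ has finite contact with the hypersurface defined by $d$ (Section~2). On the other hand, every involutive subvariety of the latter hypersurface that meets the open symplectic leaf contains such a point (Section~3).

It remains to exclude modules supported outside the open leaf. For this we use Poisson traces. Their finite-dimensionality was proved for $V/\Gamma$ in \cite{BEG}, Theorem~4, and for finitely many leaves in \cite{ES}. It has the following consequence, which we prove in the Appendix.

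\begin{theorem}\label{T3}
Let $A'=\bigcup F_j$ be a filtered algebra of weight $\ell$ such that $\gr A'/\{\gr A',\gr A'\}$ is finite-dimensional. Let $K$ be a division algebra over $\C$ with a valuation $\nu:K^\times\to\Z$, trivial on $\C$, such that
\begin{equation}\label{comm}
\nu(ab-ba)\geq\nu(a)+\nu(b)+\ell\ .
\end{equation}
Let $\rho:A'\to\Mat_r(K)$ be a unital homomorphism, $r\geq1$. If for all large $j$ the entries of the matrices in $\rho(F_j)$ have valuation $>-j$, then $A'$ has a nonzero finite-dimensional module.
\end{theorem}

Let us indicate what was known. For simple Noetherian rings there are general bounds on the number of generators and on the range of cancellation \cite{S1}, but they grow with the Krull dimension. They suffice when $\dim V=2$. For differential operators on smooth affine varieties, Coutinho and Holland \cite{CH} proved that three generators are enough. Quantized symplectic singularities are proposed as a setting for Stafford's results in \cite{Bel}. Work after \cite{BEG} on the Morita problem, such as \cite{T}, compares different parameters.

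For Weyl algebras, (\ref{main}) was conjectured in \cite{S2}. To the best of our recollection, a proof of that case, with $f$ a power of a linear form, was announced in 2026 by C.~Albert, and an extension to differential operators on smooth affine varieties was announced as well. We have no published reference for this work and do not rely on it. However, the idea of taking $f=x^N$ with $x$ non-characteristic comes from there, and we claim no novelty for Weyl algebras. Lemma~\ref{L1} below is a formal version of Kashiwara's Cauchy--Kovalevskaya theorem. The use of a very general symbol together with involutivity goes back to Bernstein and Lunts \cite{BL}. Our main new steps, Proposition~\ref{P1} and Lemma~\ref{L2}, deal with the singularities of $\Spec\,\gr A$.

\section{Characteristic Varieties}
Let $A$ be admissible, and let $X$ be the reduced spectrum of $\gr A$. This is an irreducible conical Poisson variety with finitely many symplectic leaves. In case (II) it is the closure of a nilpotent orbit \cite{J}. We write $X^\circ$ for the open leaf and $2n>0$ for its dimension. For a function $\xi$ we put $\partial_\xi:=\{\xi,\,\cdot\,\}$.

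The \emph{characteristic variety} $\Ch(M)\subseteq X$ of a module $M$ is the support of $\gr M$ for a good filtration. By Gabber's theorem \cite{G}, each of its irreducible components is \emph{involutive}: its ideal is closed under the Poisson bracket.

For $p\in X$, let $\hat A$ be the completion at $p$ of the Rees algebra $\bigoplus F_i\hbar^i$. Let $\hat M$ be the corresponding completion of the Rees module of $M$. Then $\hat A$ is a Noetherian complete local ring, $\hat M$ has no $\hbar$-torsion, and $\hat M/\hbar\hat M$ is the completion of $\gr M$ at $p$.

We need two results of Losev. Let $p$ lie on a leaf $S\neq X^\circ$. After multiplying all degrees by a suitable integer, the following hold.
\begin{enumerate}
\item[(S1)] There is an isomorphism $\hat A\cong\hat{\mathcal W}\,\hat\otimes_{\C[[\hbar]]}\,\hat A'$. Here $\hat{\mathcal W}$ is the completed Weyl algebra on a symplectic space $T$ of dimension $\dim S$, with relations $[u,v]=\hbar^\ell\omega(u,v)$. The factor $\hat A'$ is the completed Rees algebra of a filtered algebra $A'$ of weight $\ell$, and $\Spec\,\gr A'$ has finitely many leaves. Near $p$, the leaf $S$ is the zero set of the augmentation ideal of $\gr A'$.
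\item[(S2)] A nonzero finite-dimensional $A'$-module gives rise to a two-sided ideal $I\subset A$ with $\Ch(A/I)=\overline S$. Since $A$ is simple, there is no such module.
\end{enumerate}
For symplectic reflection algebras see \cite{L3}, Theorems~1.2.1 and~1.3.1. For case (I) in general see \cite{L5}, Section~2.4, and \cite{L4}, Section~3. In case (II), $A'$ is a quotient of the finite $W$-algebra at $p$; see \cite{L1}, Theorem~1.2.2, and \cite{L2}, Section~3.

The next statement is related to the generalized Bernstein inequality of \cite{L4}. We need it for modules that may not be holonomic, and we give a direct proof.

\begin{proposition}\label{P1}
If $M\neq0$, then $\Ch(M)$ meets $X^\circ$.
\end{proposition}
\begin{proof}
Let $S$ be a leaf of largest dimension meeting $\Ch(M)$, and suppose that $S\neq X^\circ$. Choose $p\in S\cap\Ch(M)$. Near $p$ we have $\Ch(M)\subseteq S$. Write $F'_j$ for the filtration on the algebra $A'$ of (S1). Then the nonzero module $\bar M:=\hat M/\hbar\hat M$ is killed by $(\gr A')_j$ for large $j$. In other words,
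\begin{equation}\label{nilp}
\hat M\cdot F'_j\hbar^j\subseteq\hbar\hat M\qquad\mbox{for}\ j\gg0\ .
\end{equation}
In particular, $\bar M$ is finite over $\hat{\mathcal W}/\hbar\hat{\mathcal W}=\C[[T]]$. By Noether normalization, there is a subspace $T_0\subseteq T$ such that $\bar M$ is finite and of rank $r>0$ over $\C[[T_0]]$.

Let $R\subseteq\hat{\mathcal W}$ be the closed subalgebra generated by $T_0$ and $\hbar$. It is a Noetherian domain, with $R/\hbar R=\C[[T_0]]$ and $[R,R]\subseteq\hbar^\ell R$. By completeness, $\hat M$ is finite over $R$. The $\hbar$-adic valuation extends to a valuation $\nu$ on the quotient division ring $K$ of $R$. Cancelling powers of $\hbar$ in a common multiple shows that $R\setminus\hbar R$ is an Ore set, and the localization $R_0$ at this set is the valuation ring. The ring $R_0/\hbar^\ell R_0$ is commutative, so (\ref{comm}) holds.

The $R_0$-module $\hat M\otimes_RR_0$ is finite and has no $\hbar$-torsion, so it is free of rank $r$. The action of $\hat A'$ commutes with $R$. Let $a\in F'_j$ act on $\hat M\otimes_RK$ as $\hbar^{-j}\cdot(a\hbar^j)$. In a basis over $R_0$, this gives a homomorphism from the opposite algebra of $A'$ to $\Mat_r(K)$. By (\ref{nilp}), it satisfies the growth condition of Theorem~\ref{T3}. The space $\gr A'/\{\gr A',\gr A'\}$ is finite-dimensional by \cite{ES}; for quotient singularities this is Theorem~4 of \cite{BEG}. So $A'$ has a nonzero finite-dimensional module, contrary to (S2).
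\end{proof}

We now turn to the local computation.

\begin{lemma}\label{L1}
Let $d,x\in A$ have symbols $h,\xi$, and put $Q:=A/(dA+x^NdA)$. Suppose that $\xi(p)=0$ and that $(\partial_\xi^mh)(p)\neq0$ for some $m\leq N$. Then $p\notin\Ch(Q)$.
\end{lemma}
\begin{proof}
Suppose that $p\in\Ch(Q)$, and take the least possible $m$. Since $h$ vanishes on $\Ch(Q)$, we have $m\geq1$. Hence $\partial_\xi$ does not vanish at $p$. Moreover,
\begin{equation}\label{nocomp}
\mbox{no component of $\Ch(Q)$ through $p$ lies in $\{\xi=0\}$.}
\end{equation}
Indeed, the ideal of such a component would contain $h$ and, by involutivity, would be stable under $\partial_\xi$.

We use the same letters $d,x$ for the corresponding homogeneous elements of the Rees algebra. The derivation $\partial:=\hbar^{-\ell}[x,\,\cdot\,]$ of $\hat A$ reduces to $\partial_\xi$ modulo $\hbar$.

Recall Taylor's formula. Suppose that a complete local $\C$-algebra has a continuous derivation $\delta$, and an element $y$ of the maximal ideal with $\delta y=1$. Then every $a$ is uniquely a sum $\sum_{j\geq0}y^jr_j$ with $\delta r_j=0$, namely
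$$
r_j=\frac1{j!}\sum_{i\geq0}\frac{(-y)^i}{i!}\,\delta^{i+j}a\ .
$$
In particular, $\delta$ is surjective.

This applies to a multiple of $\partial_\xi$ by a unit of $\hat A/\hbar\hat A$. So $\partial_\xi$ is surjective on that ring, and by completeness $\partial$ is surjective on $\hat A$. Choose $y$ in the maximal ideal of $\hat A$ with $\partial y=1$. Put $R:=\mathtt{Ker}\,\partial$ and $\bar R:=R/\hbar R$. Then $\hat A=\prod_jy^jR$ and $\hat A/\hbar\hat A=\bar R[[y]]$. The ring $R$ is Noetherian, and $x$ and $\hbar$ are central in it.

Modulo the maximal ideal of $\bar R$, the series $h$ has order $m$ in $y$. Weierstrass division, followed by successive approximation in $\hbar$, gives
\begin{equation}\label{weier}
\hat A=d\hat A+\sum_{j<m}y^jR\ .
\end{equation}
Thus $\hat Q$ is a finite $R$-module. Next, $\partial^N$ is surjective and kills the second term in (\ref{weier}), so $\partial^N(d\hat A)=\hat A$. Since $x^Na\equiv\hbar^{\ell N}\partial^Na$ modulo $\hat Ax$, we get $\hbar^{\ell N}\hat A\subseteq x^Nd\hat A+\hat Ax$. Therefore
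\begin{equation}\label{killed}
\hbar^{\ell N}\hat Q\subseteq\hat Qx\ .
\end{equation}

Put $Q_b:=\hat Q/\hbar^b\hat Q$. Let $\mathfrak p$ be a minimal prime in the support of the nonzero $\bar R$-module $Q_1/Q_1\xi$. By (\ref{nocomp}), $\xi$ lies in no minimal prime of $Q_1$. So $(Q_1)_{\mathfrak p}$ has dimension one, and $\xi$ is a parameter for it.

Any finite $R$-module $L$ killed by a power of $\hbar$ has a finite filtration whose quotients are $\bar R$-modules. Let $\len(L)$ be the sum of the lengths of these quotients localized at $\mathfrak p$. This function is additive in exact sequences. Set
$$
\chi(L):=\len(L/Lx)-\len(\mathtt{Ker}(x:L\to L))\ .
$$
Then $\chi(Q_1)$ is the multiplicity of $(Q_1)_{\mathfrak p}$ with respect to $\xi$, so it is finite and positive. As $\hat Q$ has no $\hbar$-torsion, $Q_b$ is an iterated extension of $b$ copies of $Q_1$. The snake lemma gives
$$
\len(Q_b/Q_bx)\geq\chi(Q_b)=b\,\chi(Q_1)\ .
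$$
By (\ref{killed}), the left side is a finite number independent of $b$ once $b\geq\ell N$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{T2}$(a)$}
We first produce enough points to which Lemma~\ref{L1} applies. The difficulty is that a subvariety may meet a given hypersurface only at singular points of $X$, and that the subvarieties we have to consider depend on the hypersurface.

\begin{lemma}\label{L2}
Let $n\geq2$, and let $h\in\C[X]$ be a nonzero homogeneous function. There are a homogeneous $\xi\in\C[X]$ and an integer $N$ with the following property. Every closed irreducible conical involutive subvariety $\Lambda\subseteq\{h=0\}$ that meets $X^\circ$ contains a point $p$ such that $\xi(p)=0$ and $(\partial_\xi^mh)(p)\neq0$ for some $m\leq N$.
\end{lemma}
\begin{proof}
Dividing all degrees by their greatest common divisor, we may assume that $\C^\times$ acts faithfully on $X$. Let $U\subseteq X^\circ$ be the dense open set of points with trivial stabilizer. Call a tangent vector \emph{radial} if it is a multiple, possibly zero, of the Euler field $\mathtt{Eu}$. Let $\omega$ be the symplectic form on $X^\circ$, and put $\vartheta:=\iota_{\mathtt{Eu}}\omega$. Then $d\vartheta=\ell\omega$, and $\partial_g$ is radial at $p$ if and only if $dg(p)\in\C\vartheta(p)$.

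Let $Y\subsetneq U$ be an irreducible conical closed subvariety. Then some homogeneous $g$ vanishing on $Y$ has $\partial_g$ non-radial at a general point of $Y$. Otherwise $Y$ would be a hypersurface on which $\vartheta$, and hence $\omega$, restricts to zero. This is impossible, since $2n-1>n$. By Noetherian induction, $U\cap\{h=0\}$ is a finite union of locally closed conical subvarieties $Y_i$, each with a homogeneous function $g_i\in\C[X]$ such that
\begin{equation}\label{strata}
g_i|_{Y_i}=0\ ,\qquad \partial_{g_i}\ \mbox{is nowhere radial on}\ Y_i\ .
\end{equation}

Choose $e$ such that $\bigoplus_j\C[X]_{je}$ is generated in degree $e$, and put $E:=\C[X]_{2ne}$. The elements of $E$ realize all jets of order $2n$ at every point of $U/\C^\times$. Let $k\subset\C$ be a countable algebraically closed field over which all the above data are defined. Choose $\xi\in E$ whose coordinates in a $k$-basis are algebraically independent over $k$.

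After rescaling, any point $p\in U\cap\{h=0\}$ is defined over an algebraically closed field $k_p\supseteq k$ of transcendence degree at most $2n-2$ over $k$. Counting transcendence degrees, we see that
\begin{equation}\label{generic}
\begin{array}{c}
\mbox{$\xi$ lies in no constructible subset of $E$ that is}\\
\mbox{defined over $k_p$ and has codimension $\geq2n-1$.}
\end{array}
\end{equation}

Consider the ideal generated by $\xi$ and all $\partial_\xi^mh$, $m\geq0$. For some $N$ it is generated by $\xi$ and the terms with $m\leq N$. Let $Z$ be its zero set. The ideal is stable under $\partial_\xi$, and hence so is the ideal of each component of $Z$. We must find a point of $\Lambda\cap\{\xi=0\}$ outside $Z$.

\smallskip
\noindent\emph{Step 1: $Z$ does not meet $U$.} Suppose that a component of $Z$ meets $U$. It meets some $Y_i$ in a dense subset, so $g:=g_i$ and all $\partial_\xi^mg$ vanish on it. Choose a point $p$ of this subset.

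For $\eta\in E$ with $\eta(p)=0$, the covector $d\eta(p)$ is an arbitrary element of the annihilator of $\mathtt{Eu}(p)$. This annihilator has dimension $2n-1$. So the $\eta$ with $\eta(p)=0$ and $\partial_\eta(p)$ radial form a subspace of codimension $2n-1$. By (\ref{generic}), $\partial_\xi(p)$ is not radial.

For $1\leq m\leq2n$, let $C_m$ be the set of $\eta\in E$ such that $\eta(p)=0$, the vector $\partial_\eta(p)$ is not radial, and $(\partial_\eta^jg)(p)=0$ for $2\leq j\leq m$. Let $m\geq2$, and add to $\eta\in C_{m-1}$ an element $\zeta\in E$ vanishing to order $m$ at $p$. The result stays in $C_{m-1}$, and $(\partial_\eta^mg)(p)$ changes by
$$
-(d^m\zeta)_p(\partial_g,\partial_\eta,\ldots,\partial_\eta)\ .
$$
Here $(d^m\zeta)_p$ is an arbitrary symmetric $m$-linear form on $T_pX/\C\,\mathtt{Eu}$. Both $\partial_g$ and $\partial_\eta$ are nonzero in this quotient, so the change is a nonzero linear function of $\zeta$. By induction, $C_m$ has codimension $m$. Since $\xi\in C_{2n}$, this contradicts (\ref{generic}).

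\smallskip
\noindent\emph{Step 2: the case where $\Lambda$ meets $U$.} Some $Y_i$ meets $\Lambda$ in a dense subset. Fix a point $q$ of this subset, and put $g:=g_i$. Then $g$ vanishes on $\Lambda$, so the ideal of $\Lambda$ is stable under $\partial_g$. Consider the homomorphism $\C[X]\to\C[[t]][s]$ given on homogeneous elements by
$$
a\ \longmapsto\ s^{\deg a}\sum_{m\geq0}\frac{t^m}{m!}\,(\partial_g^ma)(q)\ .
$$
Its kernel is a homogeneous prime ideal containing the ideal of $\Lambda$. It defines a conical subvariety $F\subseteq\Lambda$ passing through $q$. We have $\dim F\geq2$ by (\ref{strata}). The point of this construction is that $F$ is defined over $k_q$, although $\Lambda$ need not be.

Suppose that $\xi$ has no zero on $F\cap U$. Then its divisor on the normalization of $F$ is supported over $F\setminus U$, so this divisor is defined over $k_q$. The elements of $E$ vanishing on it with at least the same multiplicities form a subspace $E'\ni\xi$ defined over $k_q$. The ratio of any such element to $\xi$ is a regular function of degree zero on the normalization, hence a constant. So the image of $E'$ in $\C[F]_{2ne}$ is a line.

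Now $\bigoplus_j\C[F]_{je}$ is a domain of dimension at least two generated in degree $e$. Hence $\dim\C[F]_{2ne}\geq2n+1$, and $E'$ has codimension at least $2n$. This contradicts (\ref{generic}). So $\xi$ has a zero on $F\cap U$, and by Step~1 this zero lies outside $Z$.

\smallskip
\noindent\emph{Step 3: the case where $\Lambda$ does not meet $U$.} Let $p$ be a general point of $\Lambda$. Its stabilizer $\mu\subset\C^\times$ is finite and nontrivial. It acts trivially on $T_p\Lambda$ and faithfully on $T_pX$. The form $\omega$ pairs $T_pX/T_p\Lambda$ perfectly with $(T_p\Lambda)^\perp\subseteq T_p\Lambda$. So $\mu$ acts on $T_pX/T_p\Lambda$ through the character by which it scales $\omega$, and this character is faithful.

This has two consequences. First, $\omega$ vanishes on $T_p\Lambda$, so $\Lambda$ is Lagrangian. Second, near $p$ the fixed locus of each nontrivial element of $\mu$ equals $\Lambda$. So $X\setminus U$ coincides with $\Lambda$ near $p$. In particular, $\Lambda$ is a component of $X\setminus U$, and is defined over $k$.

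Since $\dim\Lambda\geq2$, Bertini's theorem provides a point $p$ as above with $\xi(p)=0$ and $d\xi|_{T_p\Lambda}\neq0$. As $\Lambda$ is Lagrangian, $\partial_\xi(p)\notin T_p\Lambda$. So the integral curve of $\partial_\xi$ through $p$ enters $U$. Since $Z$ is invariant under $\partial_\xi$, Step~1 shows that $p\notin Z$.
\end{proof}

We can now prove (\ref{main}). Let $d$ be a non-zero-divisor. Then $A/dA$ has smaller Gelfand--Kirillov dimension than $A$, so $\Ch(A/dA)\neq X$.

Suppose first that $n\geq2$. Some element of $dA$ has a symbol whose restriction $h$ to $X$ is nonzero, and we may replace $d$ by this element. Take $\xi$ and $N$ from Lemma~\ref{L2}, and lift $\xi$ to $x\in A$. Put $Q:=A/(dA+x^NdA)$. If $Q\neq0$, then by Proposition~\ref{P1} some component $\Lambda$ of $\Ch(Q)$ meets $X^\circ$. It is conical and involutive, and lies in $\{h=0\}$. So it contains a point $p$ as in Lemma~\ref{L2}, which contradicts Lemma~\ref{L1}. Thus (\ref{main}) holds with $f=x^N$.

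If $n=1$, the argument is classical (cf.\ \cite{S1}). The module $A/dA$ has dimension at most one and no nonzero finite-dimensional subquotients, so it has finite length. We show by induction on length that any torsion module $M$ of finite length equals $mdA$ for some $m\in M$. Choose a simple submodule $L$, and choose $m$ with $mdA+L=M$. We may assume that $mdA\cap L=0$. Choose a non-zero-divisor $r$ with $mdr=0$. Since $A$ is simple, there is $l\in L$ with $ldr\neq0$. Then $(m+l)dA$ contains $L$, so it equals $M$. Taking $M=A/dA$ gives (\ref{main}).

Next, let $m,m'$ be elements of a torsion module. Choose a non-zero-divisor $d$ killing both, and write $1=da+fdb$. Then $(m+m'f)db=m'$, so $m+m'f$ generates $mA+m'A$. By induction, every torsion module is cyclic.

Finally, any right ideal is a direct summand of an essential right ideal $I$. By Goldie's theorem, $I$ contains a non-zero-divisor $d$, and $I/dA$ is torsion, hence cyclic. So $I$ and its direct summands have two generators. This proves Theorem~\ref{T2}$(a)$.

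\section{Proof of Theorem~\ref{T2}$(b)$}
In this section $A$ is a Noetherian domain satisfying (\ref{main}). The arguments follow the pattern of \cite{S2}.

\begin{lemma}\label{L3}
Let $\phi,\psi_1,\psi_2:M\to A$ be module homomorphisms such that the image of $(\psi_1,\psi_2):M\to A^2$ has rank two. Then $\phi+f_1\psi_1+f_2\psi_2$ is surjective for some $f_1,f_2\in A$.
\end{lemma}
\begin{proof}
The image of $(\psi_1,\psi_2)$ is essential in $A^2$. So there are $m_1,m_2\in M$ with $\psi_i(m_j)=\delta_{ij}v_j$ and $v_j\neq0$. Choose $f_1$ so that $a:=\phi(m_1)+f_1v_1$ is nonzero. Since $A/aA$ is torsion, there is $r\neq0$ such that both $\phi(m_2)r$ and $d:=v_2r$ lie in $aA$. Choose $f_2$ with $dA+f_2dA=A$.

The image of $\phi+f_1\psi_1+f_2\psi_2$ contains $aA$, and hence $d$. It also contains $\phi(m_2)r+f_2d$, and hence $f_2d$. So it equals $A$.
\end{proof}

Let $M$ have rank at least two. Then $M$ has a homomorphism to $A^2$ with image of rank two. By Lemma~\ref{L3} there is a surjection $M\to A$, and it splits.

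Now let $(\phi,a):M\oplus A\to A$ be any surjection, with kernel $M'$. We claim that
\begin{equation}\label{sr}
\phi+a\psi:M\to A\ \mbox{is surjective for some}\ \psi:M\to A\ .
\end{equation}
This is clear if $a=0$. If $a\neq0$, the projection $M'\to M$ is injective and has torsion cokernel. Apply Lemma~\ref{L3} to $M'$, using the projection $M'\to A$ and two functionals pulled back from $M$. We obtain $\psi:M\to A$ and $(m,t)\in M'$ with $t-\psi(m)=1$. Since $\phi(m)+at=0$, we get $(\phi+a\psi)(m)=-a$. So the image of $\phi+a\psi$ contains $a$, and therefore contains $\phi(M)+aA=A$. This proves (\ref{sr}).

For $M=A^2$, statement (\ref{sr}) says that $A$ has stable rank at most two. In general, it shows that elementary automorphisms of $M\oplus A$ carry $(\phi,a)$ successively to $(\phi+a\psi,a)$, to $(\phi+a\psi,1)$ and to $(0,1)$. Hence $M'\cong M$. Any module $M'$ with $M'\oplus A\cong M\oplus A$ is the kernel of such a surjection, so Theorem~\ref{T2}$(b)$ follows.

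\section{Proof of Theorem~\ref{T1}}
The algebra $B:=B_c$ is a simple quantization of $V/\Gamma$. The slices of $V/\Gamma$ are linear quotient singularities, so $B$ is an admissible domain.

Two projective modules with the same class in $\K_0(B)$ are stably isomorphic. If their rank is at least two, they are isomorphic, by repeated use of Theorem~\ref{T2}$(b)$. Any class of positive rank has the form $[P]-[B^m]$ with $P$ projective of rank greater than $m$. By the same theorem we can split off $m$ free summands from $P$, so the class is that of a projective module. A projective module of rank one is isomorphic to a right ideal. This proves $(a)$.

Since $B$ is simple, every nonzero projective module $P$ is a generator. The algebras Morita equivalent to $H_c$ are therefore the algebras $\End(P)$. If $P$ has rank one, then $\End(P)$ embeds in a division ring. If $P$ has larger rank, it is decomposable, so $\End(P)$ is not a domain. By Morita theory, $\End(P)\cong\End(P')$ if and only if $P'\cong P\otimes_BL$ for an invertible bimodule $L$. Together with $(a)$, this proves $(b)$.

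For $(c)$, let $P\neq0$ be projective and let $M$ be a torsion $B$-module. By Theorem~\ref{T2}$(a)$, we have $M\cong B/J$ with $J\neq0$. Choose a nonzero map $\iota:P\to B$, a nonzero $d\in J\cap\iota(P)$, and $f$ as in (\ref{main}). Then $f\iota$ induces a surjection $P\to B/J$. Under the Morita equivalence, this says that every torsion $\End(P)$-module is cyclic. The last paragraph of Section~3 now applies to $\End(P)$, and Theorem~\ref{T1} is proved.

\section{Concluding Remarks}
The proof of Theorem~\ref{T1} works for any admissible domain $A$, with $\K_0(A)$ in place of $\K_0(\C\Gamma)$. In particular, it applies to the simple minimal primitive quotients of $U(\g)$. Simplicity cannot be dropped, since (\ref{main}) fails when $d$ lies in a proper two-sided ideal. The inequality in Theorem~\ref{T3} is also sharp. The Weyl algebra maps to the division ring of $\hat{\mathcal W}$, with $\ell=2$, by $u\mapsto u/\hbar$, and the valuations on $F_j$ are then $\geq-j$.

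Theorem~\ref{T1} shows that the Morita class of $H_c$ contains only countably many algebras that are not domains. The algebra $H_c$ itself corresponds to the regular representation. Also, $E_\alpha$ is an $m\times m$ matrix ring if and only if $\alpha$ is divisible by $m$. If two projective right ideals of $B_c$ have the same class, then their endomorphism rings become isomorphic after passing to $2\times2$ matrices.

We have not classified the right ideals themselves. They are not determined by $\K_0$, even for the first Weyl algebra, where they are parametrized by Calogero--Moser spaces \cite{BW}. Nor have we proved Stafford's conjecture for arbitrary simple Noetherian rings: our argument needs the symplectic geometry of $\gr A$.

Finally, Theorem~\ref{T1}$(b)$ involves the action of the Picard group on $\K_0$, which we have not computed. The Hattori--Stallings trace formulas of \cite{BEG} restrict this action but do not determine it in general. A positive answer to the following question would make $\alpha$ a complete invariant of $E_\alpha$ in the setting of \cite{BEG}.

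\medskip
\noindent\textbf{Question.} Let $\Gamma=S_m$ and let $c$ be transcendental. Does $\Pic(B_c)$ act trivially on $\K_0(B_c)$?

\section{Appendix: Proof of Theorem~\ref{T3}}
This Appendix does not use the preceding sections. We show that the matrices $\rho(F_j)$ grow subexponentially, since otherwise their traces would define nonzero Poisson traces in arbitrarily large degrees. We then show that subexponential growth forces a polynomial identity on a quotient of $A'$.

Choose $e$ such that the $e$-th Veronese subring of $(\gr A')[\hbar]$ is generated in degree $e$. Lifting symbols, we get $F_{me}=(F_e)^m$ for all $m$. Let $-w(j)$ be the least valuation of an entry of a matrix in $\rho(F_j)$. The function $w$ is nonnegative and nondecreasing, and $m\mapsto w(me)$ is subadditive. Hence
$$
\theta:=\lim_{j\to\infty}\frac{w(j)}{j}=\inf_m\frac{w(me)}{me}
$$
exists, and $0\leq\theta<1$ by hypothesis.

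Fix $\theta'$ with $\theta<\theta'<1$. Regard $K^r$ as a right vector space, and let $\nu(v)$ be the least valuation of a coordinate of $v$. Put
$$
\nu'(v):=\min_{j\geq0}\ \min_{a\in F_j}\ \bigl(\nu(\rho(a)v)+\theta'j\bigr)\ .
$$
Since $\theta'>\theta$, this is an ultrametric valuation on $K^r$ that differs from $\nu$ by a bounded amount. The sets $\{\nu'\geq t\}$ form a periodic chain of lattices over the valuation ring. A basis $v_1,\ldots,v_r$ adapted to this chain satisfies $\nu'(\sum v_ib_i)=\min_i(\nu'(v_i)+\nu(b_i))$ for all $b_i\in K$.

From now on we write matrices in this basis, and set
$$
\nu'(M):=\min_{i,j}\bigl(\nu(M_{ij})+\nu'(v_i)-\nu'(v_j)\bigr)\ ,\qquad\tr M:=\sum_iM_{ii}\in K\ .
$$
Thus $\nu'(M)$ is the operator valuation of $M$, and by construction
\begin{equation}\label{norm}
\nu'(\rho(a))\geq-\theta'j\qquad\mbox{for}\ a\in F_j\ .
\end{equation}

By (\ref{comm}), reordering a product of matrix entries changes it by a term whose valuation is larger by at least $\ell$. So identities for matrices over commutative rings hold over $K$, up to errors of that size. We need three of them.
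\begin{enumerate}
\item[(i)] $\nu(\tr[M_1,M_2])\geq\nu'(M_1)+\nu'(M_2)+\ell$.
\item[(ii)] (Cayley--Hamilton.) Up to a matrix with $\nu'\geq r\nu'(M)+\ell$, the power $M^r$ is a rational combination of terms $\tr(M^{k_1})\cdots\tr(M^{k_s})M^{k_0}$, where $s\geq1$, $k_1,\ldots,k_s\geq1$ and $\sum_{i\geq0}k_i=r$.
\item[(iii)] (Amitsur--Levitzki.) The standard polynomial $s_{2r}$ satisfies
$$
\nu'(s_{2r}(M_1,\ldots,M_{2r}))\geq\textstyle\sum_i\nu'(M_i)+\ell\ .
$$
\end{enumerate}

We claim that $\theta=0$. Choose $j_0\geq1$ such that $(\gr A')_j\subseteq\{\gr A',\gr A'\}$ for all $j\geq j_0$. For such $j$, any $a\in F_j$ is the sum of an element of $F_{j-1}$ and of commutators $[b,b']$ with $\deg b+\deg b'=j+\ell$. By (i) and (\ref{norm}),
$$
\nu(\tr\rho(a))\geq-\theta'j+\varepsilon\ ,\qquad\varepsilon:=\min\{\theta',\ \ell(1-\theta')\}\ .
$$
Apply this to the powers of $a$, and use (ii). We obtain
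\begin{equation}\label{gain}
\nu'(\rho(a^r))\geq-\theta'jr+\varepsilon\qquad\mbox{for}\ a\in F_j\ ,\ j\geq j_0\ .
\end{equation}

Let $a_1,\ldots,a_s$ lift homogeneous generators of $\gr A'$. Fix a multiple $J$ of $e$ so large that every ordered monomial in the $a_i$ of degree $J$ has an exponent $\geq j_0r$. Note that $J$ does not depend on $\theta'$. These monomials span $F_J$ modulo $F_{J-1}$. So (\ref{norm}) and (\ref{gain}) give $\nu'(\rho(a))\geq-\theta'J+\varepsilon$ for all $a\in F_J$. Since $F_{mJ}=(F_J)^m$, and $\nu'$ is within a bounded distance of $\nu$, it follows that $\theta\leq\theta'-\varepsilon/J$. Letting $\theta'\to\theta$, we get $\min\{\theta,\ell(1-\theta)\}\leq0$. Hence $\theta=0$.

Now let $I\subseteq A'$ be the two-sided ideal generated by the values of $s_{2r}$. Suppose that $I=A'$. Then $1$ is a finite sum of terms $b\,s_{2r}(b_1,\ldots,b_{2r})\,b'$. Let $D$ bound the total degrees of these terms. By (iii) and (\ref{norm}),
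$$
0=\nu'(\rho(1))\geq-\theta'D+\ell\ .
$$
This is false for small $\theta'>0$. So $A'/I$ is a nonzero finitely generated algebra satisfying a polynomial identity. By Kaplansky's theorem and the Nullstellensatz (\cite{MR}, Chapter~13), its simple modules are finite-dimensional. Theorem~\ref{T3} is proved.

\end{document}
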